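\documentclass[12pt]{amsart}
\usepackage{amssymb,esint}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Non-$C^2$ Gradient Constraints]{Optimal Regularity for Variational Problems with non-$C^2$ Gradient Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that minimizers of the Dirichlet energy under the gradient constraint
$$
|\nabla u-a(x)|\le g(x),\qquad a,g\in C^\alpha,\quad 0<\alpha<2,
$$
are locally $C^{1,\alpha/2}$ in every dimension. The exponent is optimal. It was known for an associated double obstacle problem, which is not equivalent to the constrained one, and had been conjectured for the constraint itself.

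The theorem extends to all uniformly convex constraints of power type and to quasilinear operators. For degenerate operators such as the $p$-Laplacian, the solution has a H\"older continuous gradient whenever the unconstrained equation has a H\"older gradient estimate. As an application, the reduced energy of thin-film micromagnetics has a locally $C^{0,1/2}$ minimizer.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

\subsection{Background.}

The stress function of a twisted elastic-plastic bar with cross section $\Omega$ minimizes
\begin{equation}\label{energy}
\int_\Omega\Big(\frac12|\nabla u|^2-fu\Big)\,dx
\end{equation}
under the constraint $|\nabla u|\le1$, with $f$ constant and $u=0$ on $\partial\Omega$. Brezis and Stampacchia \cite{BSt} proved $W^{2,p}$ estimates for this problem, and Caffarelli and Rivi\`ere \cite{CR} proved $C^{1,1}$ estimates. Brezis and Sibony \cite{BSi} showed that the constraint may be replaced by an obstacle. There are many extensions to other operators and other convex constraints, see \cite{Ge,Je,ChSh,DS,Saf}. In these works the constraint is independent of $x$ or smooth in $x$.

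Several models lead instead to a constraint
\begin{equation}\label{ball}
|\nabla u-a(x)|\le g(x)
\end{equation}
whose coefficients are only H\"older continuous. This happens for inhomogeneous materials, for quasi-variational inequalities in which $g$ depends on the solution \cite{RS}, and in thin-film micromagnetics \cite{DKMO,Me}, where $a$ is determined by the stray field.

Motivated by the last of these, Andersson, Shahgholian and Weiss \cite{ASW} took $g=1$ and $a\in C^\alpha$, $\alpha\le 1$, and replaced \eqref{ball} by $h^-\le u\le h^+$. Here $h^\pm$ are the largest and the smallest function satisfying \eqref{ball} and the boundary condition. They proved that the minimizer of the Dirichlet energy between these obstacles is $C^{1,\alpha/2}$. See \cite{ChSo} for further work on this obstacle problem, and \cite{CC} for one-sided estimates on solutions of eikonal equations with H\"older coefficients.

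For variable coefficients, however, the two problems are different \cite{San,RS}. For instance, let $\Omega=B_1$, $f=0$, $g=1$ and $a=\nabla\varphi$, where $\varphi\in C_c^\infty(B_{1/2})$, $|\varphi|\le1/2$ and $\max|\nabla\varphi|>1$. For zero boundary values $h^\pm=\varphi\pm(1-|x|)$. The solution of the obstacle problem is $0$, and it violates \eqref{ball}.

For the H\"older constraint itself, the only $C^1$ result that we know of is in the preprint \cite{HCA}. It treats $f=0$ and $g=1$ by an energy comparison with a constant constraint, which gives a H\"older exponent for $\nabla u$ below $\alpha/(3n+6)$. It conjectures that the optimal exponent is $\alpha/2$, and it announces without proof extensions of the non-optimal estimate to ellipsoids and to the $p$-Dirichlet energy.

\subsection{Main Result and Ideas}

Our first theorem proves this conjecture. It also allows a load, a variable and possibly vanishing threshold, and the whole range $0<\alpha<2$. For $\alpha>1$ we write $C^\alpha=C^{1,\alpha-1}$, and for $\alpha=1$ we mean Lipschitz continuity.

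\begin{thm}\label{model}
Let $0<\alpha<2$, and let $a$ and $g\ge0$ satisfy $|a|+g\le L$ and $[a]_\alpha+[g]_\alpha\le A$ in $B_2$. Let $f\in L^s(B_2)$ with $s=2n/(2-\alpha)$. If $u$ minimizes \eqref{energy} in $B_2$ under the constraint \eqref{ball}, for its own boundary values, then $u\in C^{1,\alpha/2}_{\rm loc}(B_2)$ and
$$
[\nabla u]_{\alpha/2,B_{1/4}}\le C(n,\alpha,L)\big(1+\sqrt A+\|f\|_{L^s}\big).
$$
\end{thm}

Neither the ball nor the Laplacian is essential. From now on we fix
$$
q\ge2,\qquad 0<\alpha<\frac q{q-1},\qquad \gamma=\frac\alpha q,\qquad s=\frac n{1-\gamma}.
$$
Let $K(x)\subset\overline{B_L}$, $x\in\Omega$, be nonempty compact convex sets with support functions $H(x,e)=\max_{\xi\in K(x)}e\cdot\xi$. We assume that there are $\kappa>0$ and $A\ge0$ such that the following holds for all unit vectors $e$.
\begin{itemize}
\item[(K1)] For each $x$ there is $P(x,e)\in K(x)$ such that
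$$
H(x,e)-e\cdot\xi\ge\kappa|\xi-P(x,e)|^q\quad\text{for all }\xi\in K(x).
$$
\item[(K2)] If the segment $[x-y,x+y]$ lies in $\Omega$, then
$$
|H(x+y,e)+H(x-y,e)-2H(x,e)|\le A|y|^\alpha .
$$
\end{itemize}
Condition (K1) is uniform convexity of power type $q$, and it implies $H=e\cdot P$. The sets may have corners or reduce to points. The balls in Theorem \ref{model} have $H=a\cdot e+g$ and $P=a+ge$. They satisfy (K1) with $q=2$ and $\kappa=1/(2L)$, and (K2) with constant $2A$. Balls of the $\ell^q$-norm $|\cdot|_q$ satisfy (K1) by Clarkson's inequality.

The operator is given by a field $\cA:\Omega\times\overline{B_{L+2}}\to\R^n$. We assume that there are $\theta\in(0,1)$ and $\Lambda<\infty$ with the following properties.
\begin{itemize}
\item[(A1)] $(\cA(x,\xi)-\cA(x,\xi'))\cdot(\xi-\xi')\ge0$, and $\|\cA\|_{C^{0,\theta}}\le\Lambda$.
\item[(A2)] If $x^0\in\Omega$, and $v$ satisfies $|\nabla v|\le L+1$ and $|\div\cA(x^0,\nabla v)|\le1$ in $B_1$, then $[\nabla v]_{\theta,B_{1/2}}\le\Lambda$.
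\end{itemize}
Thus (A2) only concerns the unconstrained equation with frozen coefficients. It holds by the De Giorgi--Nash theorem if $\cA$ is Lipschitz and strongly monotone in $\xi$. It holds for $\cA=|\xi|^{p-2}\xi$, $1<p<\infty$, by \cite{DB,To}.

\begin{definition}
A locally Lipschitz function $w$ is \emph{admissible} if $\nabla w(x)\in K(x)$ for a.e.\ $x$. An admissible $u$ is a \emph{local solution} if
\begin{equation}\label{VI}
\int_\Omega\cA(x,\nabla u)\cdot\nabla(w-u)\ge\int_\Omega f(w-u)
\end{equation}
for every admissible $w$ such that $w-u$ has compact support in $\Omega$.
\end{definition}

\begin{thm}[Main Theorem]\label{main}
Assume {\rm(K1), (K2), (A1), (A2)} and $f\in L^s(\Omega)$, and let $u$ be a local solution.
\begin{itemize}
\item[(i)] We have $u\in C^{1,\gamma_0}_{\rm loc}(\Omega)$ for some $\gamma_0=\gamma_0(\alpha,q,\theta)>0$.
\item[(ii)] Let $x^0\in\Omega$. Suppose that in a neighborhood of $(x^0,\nabla u(x^0))$ the matrix $D_\xi\cA$ exists, is H\"older continuous and is positive definite, and that $\cA$ is $C^{0,\beta}$ in $x$, uniformly in $\xi$, for some $\beta>\alpha/q$. Then $u\in C^{1,\alpha/q}$ near $x^0$.
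\end{itemize}
\end{thm}

For the $p$-Laplacian, (ii) applies wherever $\nabla u\ne0$. If $0\notin\partial K(x)$ for all $x$, the constraint is inactive near the remaining points.

Here are three consequences. The first concerns quasi-variational inequalities, for which existence results can be found in \cite{RS}.

\begin{cor}\label{qvi}
Let $0\le\Phi\in C^\alpha(\Omega\times\R)$ with $0<\alpha<2$. If $u$ is a local solution for $\cA=\xi$, $f\in L^\infty$ and $K(x)=\{|\xi|\le\Phi(x,u(x))\}$, then $u\in C^{1,\alpha/2}_{\rm loc}(\Omega)$.
\end{cor}

\begin{proof}
If $u$ is Lipschitz ($\lambda=0$) or $C^{1,\lambda}$, then $\Phi(\cdot,u)\in C^{\min(\alpha,1+\lambda)}$. By Theorem \ref{model} we may replace $\lambda$ by $\min(\alpha,1+\lambda)/2$. Finitely many repetitions give $\lambda=\alpha/2$.
\end{proof}

\begin{cor}\label{torsion}
Let $0<\alpha\le1$ and $1<p<\infty$. Let $\Omega$ be a bounded $C^{1,\alpha}$ domain, $0\le g\in C^{0,\alpha}(\overline\Omega)$ and $f\in L^\infty(\Omega)$. The minimizer of $\int_\Omega(\frac1p|\nabla u|^p-fu)$ in $\{u\in W^{1,p}_0(\Omega);\ |\nabla u|\le g\}$ has a H\"older continuous gradient in $\overline\Omega$. If $p=2$, it belongs to $C^{1,\alpha/2}(\overline\Omega)$.
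\end{cor}

The third concerns the thin-film model of DeSimone, Kohn, M\"uller and Otto \cite{DKMO}. Let $S\subset\R^2=\{x_3=0\}\subset\R^3$ be bounded and open, and let $h_{\rm ext}\in\R^2$. One minimizes
$$
E(m)=\frac12\int_{\R^3}|\nabla U_m|^2-\int_Sh_{\rm ext}\cdot m
$$
over all $m:S\to\R^2$ with $|m|\le1$. The potential $U_m\in\dot H^1(\R^3)$ is defined by
\begin{equation}\label{potential}
\int_{\R^3}\nabla U_m\cdot\nabla\zeta=\int_Sm\cdot\nabla'\zeta\quad\text{for all }\zeta\in C_c^\infty(\R^3),
\end{equation}
where $\nabla'=(\partial_1,\partial_2)$, and $E(m)=+\infty$ if there is no such $U_m$. The energy only sees the divergence of $m$, so minimizers are in general neither unique nor continuous.

\begin{cor}\label{film}
The minimizer of $E$ with the smallest $L^2$-norm belongs to $C^{0,1/2}_{\rm loc}(S)$.
\end{cor}

Melcher \cite{Me} proved that the gradient part of a minimizer is H\"older continuous. The reduction of the remaining part to a gradient constraint is taken from \cite{HCA}, where it gives a minimizer with a small H\"older exponent. We do not claim that $1/2$ is optimal in Corollary \ref{film}.

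Let us describe the main idea in the setting of Theorem \ref{model}. Following Brezis and Stampacchia \cite{BSt}, we compare $u$ with the solution of $u_r-r^2\Delta u_r=u$. Their argument needs $u_r$ to be admissible. This fails here, because the constraint moves by $Ar^\alpha$ over the distance $r$. Our observation is that \emph{$u_r$ is admissible wherever it is a bad approximation of $u$}. Roughly speaking, if $|u-u_r|\ge\eps r$ at a point, then $\nabla u$ oscillates by $\eps$ nearby. Its average $\nabla u_r$ then lies at depth $c\eps^2$ inside the ball, which exceeds the displacement of the ball when $\eps\gg\sqrt A\,r^{\alpha/2}$. For such $\eps$ the function $\min(u,u_r+\eps r)$ is a competitor, and testing with it gives $u\le u_r+\eps r$. We use no obstacles, no Hamilton-Jacobi theory and no Lagrange multiplier. The truncation does require $u$ to be scalar.

The next example shows that the exponent is optimal even for the torsion problem with a constant load. Its profile comes from an example of S.~M\"uller reported in \cite{ASW}.

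\begin{example}\label{sharp}
Let $w_0$ be smooth and radial, with $|\nabla w_0|\le1$ and $w_0=1-|x|$ for $|x|\ge1/4$. Put $w=w_0+(1-|x|^2)|x_2|^{1+\gamma}$. In $B_1$ we have $|\partial_2w|\le C|x_2|^\gamma$, and $|\partial_iw|\le|\partial_iw_0|+2|x_2|^{1+\gamma}$ for $i\ne2$. Since $\alpha=q\gamma\le1+\gamma$, there is a constant $C_*$ such that
$$
|\nabla w|_q\le g:=1+C_*|x_2|^\alpha,\qquad -\Delta w\le f:=C_* .
$$
Let $u$ minimize \eqref{energy} in $\{u\in H^1_0(B_1);\ |\nabla u|_q\le g\}$. Testing with $\max(u,w)$ gives $u\ge w$. Since $g=1$ on the $x_1$-axis, $u(e_1/2)\le1/2=w(e_1/2)$. Hence, for small $t$,
$$
u(e_1/2+te_2)+u(e_1/2-te_2)-2u(e_1/2)\ge|t|^{1+\gamma}.
$$
So $u\notin C^{1,\lambda}_{\rm loc}(B_1)$ for any $\lambda>\alpha/q$.
\end{example}

\begin{remark}
Some strict convexity is necessary. If $K=[-1,1]^2$ and $|\varphi'|\le1$, then $u=x_1+\varphi(x_2)$ is a local solution, since a competitor has $\partial_1(w-u)\le0$ and so equals $u$. The same reasoning along rays shows that $|x|_{q/(q-1)}$ is a local solution for $K=\{|\xi|_q\le1\}$ away from the origin. This function is no better than $C^{1,1/(q-1)}$. Thus Theorem \ref{main}(ii) cannot hold for $\alpha>q/(q-1)$. We do not treat the endpoint $\alpha=q/(q-1)$.
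\end{remark}

Section \ref{sec:lin} contains the estimate for the Laplacian, including Theorem \ref{model}. In Section \ref{sec:start} we prove Theorem \ref{main}(i), and in Section \ref{sec:main} we combine the two to obtain (ii). Corollaries \ref{torsion} and \ref{film} are proved in Section \ref{sec:app}. Two elementary lemmas are left to the Appendix.

\subsection{Notation}
Throughout, $n\ge2$ and $\Omega\subset\R^n$ is open. We write $B_r(x)$ for the open ball, $B_r=B_r(0)$, $z_+=\max(z,0)$, and $\fint$ for an average. The $C^\lambda$-seminorm on a set $D$ is $[\,\cdot\,]_{\lambda,D}$, and we omit $D$ when it is clear. The positive constants $c$ and $C$ may change from line to line. Our assumptions are preserved by the rescaling $u(x^0+Rx)/R$ with $R\le1$, so it is enough to work in $\Omega=B_2$. They are also preserved by the change of sign
\begin{equation}\label{sign}
(u,K,\cA(x,\xi),f)\longmapsto(-u,-K,-\cA(x,-\xi),-f).
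\end{equation}

\section{Optimal Regularity for the Dirichlet Energy}\label{sec:lin}

For later use we include a term in divergence form, and we keep the contributions of the different data apart.

\begin{prop}\label{linear}
Assume {\rm(K1)} and {\rm(K2)} in $B_2$. Let $u$ be a local solution in $B_2$ for $\cA(x,\xi)=\xi+b(x)$, where $b\in C^{0,\lambda}$ and $f\in L^s$. Fix exponents with
$$
\gamma\le\bar\gamma<1,\qquad \bar\gamma\le\frac1{q-1},\qquad 0<\mu<\lambda\le1,\qquad\mu\le\bar\gamma,
$$
and set
$$
\sigma(r)=r^{\bar\gamma}+\big(A^{1/q}+\|f\|_{L^s}\big)r^\gamma+[b]_\lambda r^\mu .
$$
Then $u\in C^1(B_{1/4})$ and
$$
|\nabla u(x)-\nabla u(y)|\le C\sigma(|x-y|)\quad\text{for }x,y\in B_{1/4}.
$$
The constant depends only on $n$, $L$, $\kappa$ and the exponents.
\end{prop}

Theorem \ref{model} is the case $q=2$, $b=0$, $\bar\gamma=\gamma$. In this section no constant depends on $A$, $f$ or $b$. The function $\sigma$ is increasing, $\sigma(r)/r$ is decreasing, and
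\begin{equation}\label{sigma}
r\le\sigma(r)^{q-1},\qquad Ar^\alpha+r^2\le\sigma(r)^q\qquad\text{for }0<r\le1 .
\end{equation}

Extend $u$ to an $L$-Lipschitz function on $\R^n$. Let $G$ be the kernel of $(1-\Delta)^{-1}$. It is positive, radial and radially decreasing, it has integral one, and it decays exponentially. Put $G_r=r^{-n}G(\cdot/r)$ and $u_r=G_r*u$. Then $u_r\in C^1$ and
\begin{equation}\label{resolvent}
u_r-r^2\Delta u_r=u,\qquad|u-u_r|\le C_0r .
\end{equation}

The first lemma bounds from below the depth of $\nabla u_r(x)$ in $K(x)$. It uses only that $u$ is admissible.

\begin{lem}\label{slack}
For $x\in B_1$, $0<r\le1$ and $|e|=1$,
$$
H(x,e)-e\cdot\nabla u_r(x)\ge c\Big(\frac{|u_r(x)-u_{r/2}(x)|}r\Big)^q-C\sigma(r)^q .
$$
\end{lem}

\begin{proof}
Let $P=P(x,e)$. By (K1) at $x\pm y$ and Lemma \ref{contact}, for a.e.\ $y\in B_1$,
$$
H(x\pm y,e)-e\cdot\nabla u(x\pm y)\ge c|\nabla u(x\pm y)-P|^q-C(A|y|^\alpha+|y|^2).
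$$
We add the two inequalities and use (K2) to get
\begin{multline*}
2H(x,e)-e\cdot\big(\nabla u(x+y)+\nabla u(x-y)\big)\\
\ge c|\nabla u(x+y)-P|^q-C(A|y|^\alpha+|y|^2).
\end{multline*}
For large $C$ this also holds when $|y|\ge1$, because $H$, $P$ and $\nabla u$ are bounded by $L$. Integrating against $G_r$ and using \eqref{sigma}, we find
\begin{equation}\label{variance}
H(x,e)-e\cdot\nabla u_r(x)\ge c\int G_r(y)|\nabla u(x+y)-P|^q\,dy-C\sigma(r)^q .
\end{equation}
Since $G$ is even,
$$
\frac{d}{dt}u_t(x)=\int G(y)\,y\cdot\big(\nabla u(x+ty)-P\big)\,dy .
$$
For $r/2\le t\le r$ we have $G_t\le2^nG_r$. By H\"older's inequality, $|\frac d{dt}u_t(x)|^q$ is therefore at most $C$ times the integral in \eqref{variance}. Integration in $t$ finishes the proof.
\end{proof}

\begin{lem}\label{approx}
We have $|u-u_r|\le Cr\sigma(r)$ in $B_{1/2}$ for every $r>0$.
\end{lem}

\begin{proof}
Let $d(x)=1-|x|$. For $\delta>0$ define
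$$
N=\sup_{x\in B_1,\ r>0}\ \frac{|u(x)-u_r(x)|}{r\big(\sigma(r/d(x))+\delta\big)},
$$
which is finite by \eqref{resolvent}. It suffices to bound $N$ independently of $\delta$. We may thus assume that $N$ exceeds any given constant.

Choose $x^0$ and $r$ for which the quotient is at least $9N/10$. By \eqref{sign} we may assume $u(x^0)>u_r(x^0)$. Set
$$
d_0=d(x^0),\qquad\rho=d_0/10,\qquad\eps=N\big(\sigma(r/d_0)+\delta\big).
$$
From \eqref{resolvent} we get $\eps\le2C_0$, and so $(r/d_0)^{\bar\gamma}\le2C_0/N$. For large $N$ this and \eqref{sigma} give
\begin{equation}\label{small}
3nr^2\le\rho^2,\qquad\sigma(r)\le\eps/N,\qquad r/d_0\le(\eps/N)^{q-1}.
\end{equation}
In $\overline{B_\rho(x^0)}$ we have $d\ge9d_0/10$, so the definition of $N$ yields
\begin{equation}\label{apriori}
|u-u_r|\le\frac{10}9\eps r,\qquad|u-u_{r/2}|\le\frac59\eps r .
\end{equation}
In this ball define
$$
\psi=\eps r\Big(\frac23+\frac{|x-x^0|^2}{\rho^2}\Big),\qquad z=u-u_r-\psi .
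$$
Then $z(x^0)\ge\eps r/5$, and $z<0$ on $\partial B_\rho(x^0)$. For $k\ge0$ we extend $\phi_k=(z-k)_+$ by zero outside the ball.

\medskip
\noindent\textbf{Claim 1:} {\sl If $N$ is large, then $u-\phi_k$ is admissible for every $k\ge0$.}

\noindent\textsl{Proof of Claim 1:}
Let $z(x)>0$. Then $u(x)-u_r(x)>2\eps r/3$, and \eqref{apriori} gives $|u_r(x)-u_{r/2}(x)|\ge\eps r/9$. By \eqref{small},
$$
|\nabla\psi|\le20\,\eps r/d_0\le20N^{1-q}\eps^q .
$$
Lemma \ref{slack} now shows that for all unit vectors $e$,
$$
H(x,e)-e\cdot\nabla(u_r+\psi)(x)\ge\big(c-CN^{-q}-20N^{1-q}\big)\eps^q>0 .
$$
Thus $\nabla(u_r+\psi)(x)\in K(x)$. The gradient of $u-\phi_k$ is $\nabla(u_r+\psi)$ in $\{z>k\}$ and $\nabla u$ a.e.\ elsewhere. This proves the claim.

\medskip
\noindent\textbf{Claim 2:} {\sl We have $z\le Cr\sigma(r)$.}

\noindent\textsl{Proof of Claim 2:}
By \eqref{resolvent} and \eqref{small},
$$
\Delta(u_r+\psi)=-\frac{z+\psi}{r^2}+\frac{2n\eps r}{\rho^2}\le-\frac z{r^2}.
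$$
Taking $w=u-\phi_k$ in \eqref{VI}, we therefore obtain
$$
\int\big(|\nabla\phi_k|^2+r^{-2}\phi_k^2\big)\le\int\big(f\phi_k-b\cdot\nabla\phi_k\big).
$$
Let $\tilde b$ be a standard mollification of $b$ at scale $r$. Then $|b-\tilde b|+r|\div\tilde b|\le C[b]_\lambda r^\lambda$ in $B_1$, and so
$$
\Big|\int b\cdot\nabla\phi_k\Big|\le C[b]_\lambda r^\lambda\int\big(|\nabla\phi_k|+r^{-1}\phi_k\big).
$$
Young's inequality gives
\begin{equation}\label{levels}
\int\big(|\nabla\phi_k|^2+r^{-2}\phi_k^2\big)\le C\int_{\{z>k\}}\big(r^2f^2+[b]_\lambda^2r^{2\lambda}\big).
\end{equation}
Let $Z(y)=\phi_0(x^0+ry)/r$ and $\omega(k)=|\{Z>k\}|$, so that $\omega(k)\le Cr^{-n}$. Fix a finite $t\ge s$ with $\lambda-n/t\ge\mu$, and recall that $1-n/s=\gamma$. Rescaling \eqref{levels} and using H\"older's inequality, we get for all $k>0$
\begin{align*}
\|(Z-k)_+\|_{H^1(\R^n)}^2&\le C\|f\|_{L^s}^2r^{2\gamma}\omega(k)^{1-2/s}+C[b]_\lambda^2r^{2\lambda}\omega(k)\\
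&\le C\sigma(r)^2\big(\omega(k)^{1-2/s}+\omega(k)^{1-2/t}\big).
\end{align*}
The claim follows from Lemma \ref{stampacchia}.

\medskip
By Claim 2 and \eqref{small}, $\eps r/5\le z(x^0)\le C\eps r/N$. Hence $N\le C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
For $j\ge2$ let $r_j=2^{-j}$ and $w_j=u_{r_{j+1}}-u_{r_j}$, so that $u=u_{1/4}+\sum_jw_j$. By Lemma \ref{approx} and \eqref{resolvent},
$$
|w_j|+r_j^2|\Delta w_j|\le Cr_j\sigma(r_j)\quad\text{in }B_{1/2}.
$$
Fix $\vartheta\in(\bar\gamma,1)$. Interior estimates for the Laplacian in balls of radius $r_j$ give, for $x,y\in B_{1/4}$,
$$
|\nabla w_j(x)|\le C\sigma(r_j),\qquad|\nabla w_j(x)-\nabla w_j(y)|\le C\sigma(r_j)\big(|x-y|/r_j\big)^\vartheta .
$$
We use the first bound when $r_j\le|x-y|$ and the second one otherwise. All exponents in $\sigma$ lie in $(0,\vartheta)$, so the resulting sum is at most $C\sigma(|x-y|)$. Finally $[\nabla u_{1/4}]_{\vartheta,B_{1/4}}\le C$, since $\nabla u_{1/4}$ and $\Delta u_{1/4}$ are bounded.
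\end{proof}

\section{Starting Regularity for Degenerate Operators}\label{sec:start}

Before we can linearize a quasilinear operator we need to know that $\nabla u$ is continuous. To prove this we replace $u_r$ by a nonlinear resolvent $v$. The operator may degenerate, so we have no kernel that represents $\nabla v$ as an average of $\nabla u$. We create the required depth by averaging $v$ once more, on a scale so small that its equation is hardly disturbed.

\begin{prop}\label{start}
Under the assumptions of Theorem \ref{main} with $\Omega=B_2$, we have $u\in C^{1,\gamma_0}_{\rm loc}(B_{1/2})$ for some $\gamma_0=\gamma_0(\alpha,q,\theta)\in(0,\gamma)$.
\end{prop}

\begin{proof}
Here constants may depend on all the data. Decreasing $\theta$, we may assume $\theta\le\gamma$. Fix $x^0\in B_{1/2}$, let $\eps>0$ be small, and set
$$
\ell=\frac3{\theta^2},\qquad\nu=\frac{4q(1+\ell)}{\theta^2},\qquad r=\eps^\nu,\qquad\rho=\sqrt r,\qquad t=\eps^\ell r .
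$$
Thus $t\ll r\ll\rho$ and
\begin{equation}\label{scales}
\rho^{\theta/2}=\eps^{q(1+\ell)/\theta},\qquad r^\theta\le\rho^\theta\le\eps^4 .
\end{equation}
By Lemma \ref{contact} there is $\delta=C\rho^\theta\le1$ such that $|H(x,e)-H(x^0,e)|\le\delta$ for $x\in B_{2\rho}(x^0)$ and $|e|=1$. For these $x$ the set $K(x)$ is contained in
$$
K^+=K(x^0)+\overline{B_\delta}\subset\overline{B_{L+1}} .
$$
We write $\cA_0=\cA(x^0,\cdot)$.

\medskip
\noindent\textbf{Claim 1:} {\sl There is a Lipschitz function $v$ such that}
\begin{equation}\label{veq}
\nabla v\in K^+\ \text{a.e.}\quad\text{and}\quad v-r^2\div\cA_0(\nabla v)=u\quad\text{in }B_{2\rho}(x^0).
\end{equation}

\noindent\textsl{Proof of Claim 1:}
Pick $\xi_0\in K(x^0)$ and let $\Gamma(y)=\max_{\xi\in K^+}(\xi-\xi_0)\cdot y$. This function is subadditive, and $\Gamma(y)\ge\delta|y|$. A function $w$ on an open convex set is Lipschitz with $\xi_0+\nabla w\in K^+$ a.e.\ if and only if
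\begin{equation}\label{gauge}
w(x)-w(y)\le\Gamma(x-y)\quad\text{for all }x,y .
\end{equation}
In particular $\tilde u=u-\xi_0\cdot x$ satisfies \eqref{gauge} in $D=\overline{B_{2\rho}(x^0)}$. The function
$$
W(x)=\min\Big\{\min_{y\in D}\big(\tilde u(y)+\Gamma(x-y)\big),\ \max_D\tilde u\Big\}
$$
satisfies \eqref{gauge} in $\R^n$, equals $\tilde u$ in $D$, and is constant outside a compact set. We restrict it to a large cube and extend it periodically, which preserves \eqref{gauge}. Let $\mathbb T$ be the corresponding torus and
$$
\mathcal C=\{w\in H^1(\mathbb T);\ |\xi_0+\nabla w|\le L+2\}.
$$
A monotone, continuous and coercive variational inequality on a nonempty closed convex subset of a Hilbert space has a solution \cite[Chapter III]{KS}. Hence there is $V\in\mathcal C$ with
$$
\int_{\mathbb T}\Big(r^2\cA_0(\xi_0+\nabla V)\cdot\nabla(w-V)+(V-W)(w-V)\Big)\ge0\quad\text{for all }w\in\mathcal C .
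$$
Coercivity holds here because the gradients in $\mathcal C$ are uniformly bounded.

Let $V_1,V_2$ be solutions for data $W_1\le W_2$. Testing with $\min(V_1,V_2)$ and $\max(V_1,V_2)$ respectively, and using monotonicity, we get $\int(V_1-V_2)_+^2\le0$. We apply this comparison principle to $W(\cdot+y)\le W+\Gamma(y)$ and conclude that $V$ satisfies \eqref{gauge}. In particular $|\xi_0+\nabla V|\le L+1$, so all small smooth variations of $V$ are allowed. Thus $v=\xi_0\cdot x+V$ satisfies \eqref{veq}, and the claim is proved.

\medskip
We test \eqref{veq} with a standard mollifier of radius $\tau\le r$ centered at $x\in B_{3\rho/2}(x^0)$. As $u-v$ is Lipschitz, (A1) gives
\begin{equation}\label{tested}
|u(x)-v(x)|\le C\tau+\frac{Cr^2}\tau\fint_{B_\tau(x)}|\nabla v-\xi|^\theta\quad\text{for every }\xi\in\overline{B_L}.
\end{equation}
The choice $\tau=r$ shows that $|u-v|\le C_1r$ in $B_{3\rho/2}(x^0)$, with $C_1\ge1$. Hence $|\div\cA_0(\nabla v)|\le C_1/r$ there. Applying (A2) in balls of radius $r/C_1$, and using that $\nabla v$ is bounded, we obtain
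\begin{equation}\label{vholder}
|\nabla v(x)-\nabla v(y)|\le C\big(|x-y|/r\big)^\theta\quad\text{for }x,y\in B_{5\rho/4}(x^0).
\end{equation}
In $\overline{B_\rho(x^0)}$ define
$$
\bar v(x)=\fint_{B_t(x)}v,\qquad\psi=\eps r+2C_1r\frac{|x-x^0|^2}{\rho^2},\qquad z=u-\bar v-\psi .
$$
Then
\begin{equation}\label{errors}
|\bar v-v|\le Ct,\qquad|\nabla\bar v-\nabla v|\le C\eps^{\ell\theta},\qquad|\nabla\psi|\le C\rho .
\end{equation}
For small $\eps$ it follows that $z<0$ on $\partial B_\rho(x^0)$, and that
\begin{equation}\label{gap}
u-v\ge\eps r/2\quad\text{in }\{z>0\}.
\end{equation}

\medskip
\noindent\textbf{Claim 2:} {\sl If $z(x)>0$, then $\nabla(\bar v+\psi)(x)\in K(x)$.}

\noindent\textsl{Proof of Claim 2:}
Let $|e|=1$ and $P=P(x^0,e)$. From \eqref{gap} and \eqref{tested} with $\tau=t$ we get $\fint_{B_t(x)}|\nabla v-P|^\theta\ge c\eps^{1+\ell}$. By Jensen's inequality and \eqref{scales},
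$$
\fint_{B_t(x)}|\nabla v-P|^q\ge c\rho^{\theta/2}.
$$
Condition (K1) at $x^0$ implies $H(x,e)-e\cdot\xi\ge c|\xi-P|^q-C\delta$ for all $\xi\in K^+$. We take $\xi=\nabla v(y)$, average over $y\in B_t(x)$, and use \eqref{errors}:
$$
H(x,e)-e\cdot\nabla(\bar v+\psi)(x)\ge c\rho^{\theta/2}-C\rho^\theta-C\rho .
$$
The right-hand side is positive for small $\eps$, which proves the claim.

\medskip
\noindent\textbf{Claim 3:} {\sl We have $|u-v|\le C\eps r$ in $B_r(x^0)$.}

\noindent\textsl{Proof of Claim 3:}
For $j=0,1,\dots$ let $\phi_j=(z-j\eps r)_+$, extended by zero, and $\omega_j=|\{\phi_j>0\}|$. By Claim 2, $u-\phi_j$ is admissible and $|\nabla\phi_j|\le2L$. Also $\phi_j\le Cr$. In $\{\phi_j>0\}$, (A1), \eqref{scales} and \eqref{errors} give
$$
\cA(x,\nabla u)\cdot\nabla\phi_j\ge\cA(x,\nabla(\bar v+\psi))\cdot\nabla\phi_j\ge\cA_0(\nabla v)\cdot\nabla\phi_j-C\eps^3 .
$$
We insert this in \eqref{VI} with $w=u-\phi_j$, and use \eqref{veq} and \eqref{gap}. The result is
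\begin{equation}\label{decay}
\frac{\eps^2}2\omega_{j+1}\le\frac1{r^2}\int(u-v)\phi_j\le C\eps^3\omega_j+Cr\omega_j^{1-1/s}.
\end{equation}
Fix an integer $J>n(1+\nu)$, and suppose that $\max z\ge(J+1)\eps r$. Since $\phi_0$ is Lipschitz, $\omega_j\ge c(\eps r)^n$ for $j\le J$. For these $j$,
$$
r\omega_j^{-1/s}\le Cr^\gamma\eps^{-1}\le C\eps^3
$$
by \eqref{scales}, and \eqref{decay} becomes $\omega_{j+1}\le C\eps\,\omega_j$. Therefore
$$
c\eps^{n(1+\nu)}\le\omega_J\le C\eps^J,
$$
which is false for small $\eps$. Hence $z\le(J+1)\eps r$. As $\psi\le2\eps r$ in $B_r(x^0)$, this gives the upper bound for $u-v$. The lower bound follows from \eqref{sign}, with $-v$ in place of $v$.

\medskip
To conclude, let $l$ be the first order Taylor polynomial of $v$ at $x^0$, and let $R=\eps^{1/(1+\theta)}r$. By Claim 3 and \eqref{vholder},
$$
\sup_{B_R(x^0)}|u-l|\le C\eps r+CR^{1+\theta}r^{-\theta}\le CR^{1+\gamma_0},\qquad\gamma_0=\frac\theta{1+\nu(1+\theta)} .
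$$
Such an affine function exists for every $x^0\in B_{1/2}$ and every small $R$, with uniform constants. The proposition follows from Campanato's characterization of $C^{1,\gamma_0}$.
\end{proof}

\section{Regularity for Quasilinear Operators (Proof of Main Theorem)}\label{sec:main}

\subsection{Heuristic arguments}
Once $\nabla u$ is H\"older continuous, the operator is a perturbation of a linear one in a small ball $B_\rho$, and the error carries a factor $\rho^\chi$ with $\chi>0$. We apply Proposition \ref{linear} in this ball. At scale $r$ the localization costs $(r/\rho)^{\bar\gamma}$. Since we may take $\bar\gamma>\gamma$, we can afford to let $\rho$ be a positive power of $r$. The factor $\rho^\chi$ then improves the H\"older exponent by a fixed amount, and we reach $\gamma$ in finitely many steps.

\subsection{Proof of the Main Theorem}
Part (i) is Proposition \ref{start}. For (ii), we use (i) to choose balls $B\ni x^0$ and $B'\supset\nabla u(B)$ such that the assumptions of (ii) hold uniformly in $B\times B'$. Let $\theta'$ be a H\"older exponent of $D_\xi\cA$ there. Fix $\bar\gamma$ with $\gamma<\bar\gamma<1/(q-1)$, and set
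$$
\tau=1-\gamma/\bar\gamma,\qquad\chi=\min(\beta-\gamma,\theta'\gamma_0).
$$
It suffices to show that, for $\gamma_0\le\lambda<\gamma$,
\begin{equation}\label{step}
u\in C^{1,\lambda}_{\rm loc}(B)\quad\Longrightarrow\quad u\in C^{1,\min(\gamma,\,\lambda+\tau\chi/2)}_{\rm loc}(B).
\end{equation}

Let $y$ vary in a compact subset of $B$, and let $\rho$ be small. Put
$$
M=D_\xi\cA(y,\nabla u(y)),\qquad b(x)=\cA(x,\nabla u(x))-M\nabla u(x),
$$
and let $T$ be the positive square root of $(M+M^t)/2$. For $x,x'\in y+\rho TB_2$,
$$
|b(x)-b(x')|\le C|x-x'|^\beta+C\rho^{\theta'\lambda}|\nabla u(x)-\nabla u(x')|\le C\rho^\chi|x-x'|^\lambda .
$$
In \eqref{VI} we write $\cA(x,\nabla u)=M\nabla u+b$. The antisymmetric part of $M$ does not contribute, because $w-u$ has compact support. Hence $\hat u(x)=u(y+\rho Tx)/\rho$ is a local solution in $B_2$ for the field $\xi+\hat b(x)$, with data
$$
\hat b(x)=T^{-1}b(y+\rho Tx),\quad\hat f(x)=\rho f(y+\rho Tx),\quad\hat K(x)=TK(y+\rho Tx).
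$$
The support function of $\hat K(x)$ is $|Te|\,H(y+\rho Tx,Te/|Te|)$. So $\hat K$ satisfies (K1) with uniform constants, and (K2) with constant $C\rho^\alpha$. Moreover $\|\hat f\|_{L^s}\le C\rho^\gamma$ and $[\hat b]_\lambda\le C\rho^{\lambda+\chi}$.

We apply Proposition \ref{linear} with some $\mu\in(0,\lambda)$ such that $\mu\ge\lambda-\tau\chi/2$. Scaling back, we obtain for $r=|y'-y|\le c\rho$
$$
|\nabla u(y')-\nabla u(y)|\le C\big((r/\rho)^{\bar\gamma}+r^\gamma+\rho^\chi r^\mu\big).
$$
For small $r$ we may choose $\rho=r^\tau$. The right-hand side is then at most $C(r^\gamma+r^{\lambda+\tau\chi/2})$. This proves \eqref{step} and the theorem. \qed

\section{Applications to Torsion and Micromagnetics}\label{sec:app}

\subsection{Proof of Corollary \ref{torsion}}
Interior regularity follows from Theorem \ref{main}. At the boundary we use an odd reflection.

Let $\mathbf n$ be the unit normal of $\partial\Omega$. Since $|\mathbf n(x)\cdot(y-x)|\le C|y-x|^{1+\alpha}$ on $\partial\Omega$, Whitney's extension theorem gives a $C^{1,\alpha}$ map $\mathcal R:\R^n\to\R^n$ with $\mathcal R(x)=x$ and $D\mathcal R=I-2\mathbf n\otimes\mathbf n$ on $\partial\Omega$. On a small ball $B$ centered on $\partial\Omega$, it is a diffeomorphism onto its image that exchanges the two sides of $\partial\Omega$. In $B^-=B\setminus\overline\Omega$ set
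\begin{gather*}
J=|\det D\mathcal R|,\qquad Q=(D\mathcal R^tD\mathcal R)^{-1},\\
u=-u\circ\mathcal R,\qquad g=g\circ\mathcal R,\qquad f=-J\,f\circ\mathcal R .
\end{gather*}
In $B\cap\overline\Omega$ set $J=1$ and $Q=I$. Then $J,Q,g\in C^{0,\alpha}(B)$, and $u$ is Lipschitz in $B$. Define
$$
K(x)=\{\xi;\ Q\xi\cdot\xi\le g^2\},\qquad\cA(x,\xi)=J\,(Q\xi\cdot\xi)^{(p-2)/2}Q\xi .
$$
These ellipsoids satisfy (K1) and (K2) with $q=2$. The field satisfies (A1). It also satisfies (A2), because its frozen versions are $p$-Laplacians in suitable linear coordinates.

The extended $u$ is admissible. Let $u+\phi$ be admissible, with $\phi$ compactly supported in $B$. Put $\phi_1=\phi$ in $B\cap\Omega$ and $\phi_2=-\phi\circ\mathcal R^{-1}$ in $\mathcal R(B^-)$, and extend both by zero to $\Omega$. Then $|\nabla(u+\phi_i)|\le g$ in $\Omega$, and $\phi_1+\phi_2=0$ on $\partial\Omega$. So $u+(\phi_1+\phi_2)/2$ is a competitor in the original problem. After a change of variables in the terms containing $\phi_2$, the variational inequality for this competitor is exactly \eqref{VI} for $w=u+\phi$.

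Thus $u$ is a local solution in $B$, and Theorem \ref{main}(i) applies. If $p=2$, part (ii) applies at every point, with $\beta=\alpha$. \qed

\subsection{Proof of Corollary \ref{film}}
The energy is strictly convex in $U_m$. Hence all minimizers have the same potential $U$, and they form a closed convex subset of $L^2(S)$.

\medskip
\noindent\textbf{Claim 1:} {\sl Minimizers exist, and every point of $S$ has a neighborhood in $\R^3$ in which $\nabla'U$ is bounded.}

\noindent\textsl{Proof of Claim 1:}
As in \cite{Me}, we pass to the dual problem. Let $X$ be the completion of $C_c^\infty(\R^3)$ in the norm $\|\nabla\zeta\|_{L^2(\R^3)}+\|\nabla'\zeta\|_{L^2(S)}$. For $0<\eps\le1$ let $U^\eps$ minimize in $X$ the functional
$$
\frac12\int_{\R^3}|\nabla\zeta|^2+\int_SF_\eps(\nabla'\zeta-h_{\rm ext}),\qquad F_\eps(\xi)=\sqrt{\eps^2+|\xi|^2}+\frac\eps2|\xi|^2 .
$$
Write $\xi^\eps=\nabla'U^\eps-h_{\rm ext}$. Comparison with $\zeta=0$ gives
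\begin{equation}\label{dualbound}
\int_{\R^3}|\nabla U^\eps|^2+\int_S\big(|\xi^\eps|+\eps|\xi^\eps|^2\big)\le C .
\end{equation}
The Euler--Lagrange equation says that $U^\eps$ is the potential of $m^\eps=-DF_\eps(\xi^\eps)$. By density, \eqref{potential} may be tested with $U^\eps$. So if $|m|\le1$ and $E(m)<\infty$, convexity gives
$$
E(m)-E(m^\eps)\ge\int_S(m-m^\eps)\cdot\xi^\eps\ge-\eps|S|,
$$
where we used $DF_\eps(\xi)\cdot\xi\ge|\xi|-\eps$. Also $|m^\eps|\le1+\eps|\xi^\eps|$. By \eqref{dualbound} and lower semicontinuity, a subsequence of $m^\eps$ converges weakly in $L^2$ to a minimizer of $E$, and $U^\eps\rightharpoonup U$ along it. It remains to bound $\xi^\eps$ uniformly.

Let $B\subset\R^3$ be a ball centered on $S$ with $\overline B\cap\{x_3=0\}\subset S$. Let $v$ be plus or minus a component of $\xi^\eps$. For fixed $\eps$ the matrix $D^2F_\eps$ is bounded and uniformly positive. Difference quotients in the tangential directions therefore show that $v$ and its trace on $S$ are of class $H^1$ in $B$. They also give
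$$
\int_{\R^3}\nabla v\cdot\nabla\zeta+\int_SD^2F_\eps(\xi^\eps)\nabla'v\cdot\nabla'\zeta=0
$$
for $\zeta$ of the same class with compact support in $B$.

Take $\zeta=\eta^2(v-k)_+$ with $k\ge1$ and $\eta\in C_c^\infty(B)$. Where $v>1$ we have $0\le D^2F_\eps(\xi^\eps)\le2I$. Let $\pi$ be the sum of Lebesgue measure in $\R^3$ and area measure on $S$. The Sobolev and trace inequalities, followed by the Cauchy--Schwarz inequality in the equation, give
$$
\|\eta(v-k)_+\|_{L^4(\pi)}^2\le C\int_{\R^3}\big|\nabla\big(\eta(v-k)_+\big)\big|^2\le C\int|\nabla\eta|^2(v-k)_+^2\,d\pi ,
$$
with $C$ independent of $\eps$ and $k$. De Giorgi's iteration for local boundedness uses only this inequality; see the proof of \cite[Theorem 4.1]{HL}, including the passage from the $L^2$- to the $L^1$-norm. It yields $v\le1+C\|v\|_{L^1(B,\pi)}$ in the concentric ball of half the radius. The right-hand side is bounded by \eqref{dualbound}, and the claim follows.

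\medskip
\noindent\textbf{Claim 2:} {\sl Let $m$ be a minimizer. Every point of $S$ is the center of a disc $D$ in which $\div m=\div m_0$, for a field $m_0\in C^{0,3/4}(D)$ with}
$$
|m_0(x+y)+m_0(x-y)-2m_0(x)|\le C|y| .
$$

\noindent\textsl{Proof of Claim 2:}
Choose $D\Subset S$ and $d>0$ such that $D\times(-d,d)$ is compactly contained in the neighborhood from Claim 1. Let $\eta\in C_c^\infty(-d,d)$ be equal to $1$ near $0$. For $\varphi\in C_c^\infty(D)$ we take $\zeta=\varphi\,\eta(x_3)$ in \eqref{potential}:
$$
\int_Dm\cdot\nabla'\varphi=\int_D\Big(\int\eta\,\nabla'U\,dx_3\Big)\cdot\nabla'\varphi+\int_D\Big(\int\eta'\,\partial_3U\,dx_3\Big)\varphi .
$$
Since $U$ is harmonic for $x_3\ne0$, the last inner integral is smooth. So we may take $m_0=\int\eta\,\nabla'U\,dx_3$ plus a smooth field. By Claim 1 and the derivative estimates for harmonic functions, the $j$-th order differences of $\nabla'U(\cdot,x_3)$ with step $y$ are at most $C\min(1,|y/x_3|^j)$. Integrating in $x_3$, for $j=1$ and $j=2$, proves the claim.

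\medskip
Now let $m$ be the minimizer with the smallest $L^2$-norm, and let $\perp$ denote rotation by a right angle. By Claim 2 we can write $m=(\nabla u-a)^\perp$ in $D$, where $u$ is Lipschitz and $a^\perp=-m_0$. The discs $K(x)=\overline{B_1(a(x))}$ satisfy (K1) and (K2) with $q=2$ and $\alpha=1$.

Let $w$ be admissible, with $w-u$ compactly supported in $D$. Adding $\nabla^\perp(w-u)$ to $m$ preserves the constraint and changes neither $U_m$ nor $\int_Sm$. The result is therefore another minimizer, and the choice of $m$ implies
$$
\int_D(\nabla u-a)\cdot\nabla(w-u)\ge0 .
$$
Proposition \ref{linear}, with $b=-a$, $\lambda=3/4$ and $\mu=\bar\gamma=1/2$, gives $\nabla u\in C^{0,1/2}_{\rm loc}(D)$. Hence $m\in C^{0,1/2}_{\rm loc}(S)$. \qed

\section{Appendix: Remarks on Convex Sets and Level Sets.}

The first lemma shows that the contact point $P$ moves with exactly the H\"older exponent $\gamma=\alpha/q$. Since $H=e\cdot P$, the same bound holds for $H$.

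\begin{lem}\label{contact}
Assume {\rm(K1)} and {\rm(K2)} in $B_2$. For $x,y\in B_1$ and $|e|=1$,
$$
|P(x+y,e)-P(x,e)|\le C\big(A^{1/q}|y|^\gamma+|y|\big),
$$
where $C=C(\alpha,q,\kappa,L)$.
\end{lem}

\begin{proof}
We write $P(x)=P(x,e)$. Let $z\pm y\in B_2$, and put $\delta=A|y|^\alpha/2$ and $\bar P=(P(z+y)+P(z-y))/2$. By (K2), $e'\cdot\bar P\le H(z,e')+\delta$ for every unit vector $e'$. Hence there is $\xi\in K(z)$ with $|\xi-\bar P|\le\min(\delta,2L)$. Again by (K2), $e\cdot\bar P\ge H(z,e)-\delta$, so (K1) gives $\kappa|\xi-P(z)|^q\le2\delta$. Altogether
$$
|P(z+y)+P(z-y)-2P(z)|\le CA^{1/q}|y|^\gamma .
$$
We pass to first differences by Marchaud's classical argument. The function $D(y)=P(x+y)-P(x)$ satisfies $|D(2y)-2D(y)|\le CA^{1/q}|y|^\gamma$ for $|y|<1/2$. For $y\ne0$ choose $J\ge0$ with $1/2\le2^J|y|<1$. Since $\gamma<1$,
$$
|D(y)|\le2^{-J}|D(2^Jy)|+CA^{1/q}\sum_{j=0}^{J-1}2^{-j}|2^jy|^\gamma\le4L|y|+CA^{1/q}|y|^\gamma .
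$$
\end{proof}

The second lemma is a variant of Stampacchia's maximum principle. Its constant does not depend on the size of the support.

\begin{lem}\label{stampacchia}
Let $n<s\le t<\infty$ and $M>0$. Let $Z\ge0$ be Lipschitz with compact support in $\R^n$, and put $\omega(k)=|\{Z>k\}|$. If
$$
\|(Z-k)_+\|_{H^1(\R^n)}^2\le M^2\big(\omega(k)^{1-2/s}+\omega(k)^{1-2/t}\big)\quad\text{for all }k>0,
$$
then $Z\le C(n,s,t)M$.
\end{lem}

\begin{proof}
We may assume $M=1$. Let $k_0=\inf\{k>0;\ \omega(k)\le1\}$. If $k_0>0$, then $Y=\sup_{0<k<k_0}k^t\omega(k)$ is finite, and for $0<k<k_0$
$$
(k/2)^2\omega(k)\le2\,\omega(k/2)^{1-2/t}\le2Y^{1-2/t}(k/2)^{2-t}.
$$
Thus $Y\le2^{t+1}Y^{1-2/t}$, and $k_0^t\le Y\le C$.

For $l>k>k_0$ we have $\omega(k)\le1$, so the Sobolev and H\"older inequalities give
$$
(l-k)\,\omega(l)\le C\omega(k)^{\frac1n+\frac12}\|\nabla(Z-k)_+\|_{L^2}\le C\omega(k)^{1+\frac1n-\frac1s}.
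$$
The last exponent is larger than one. Stampacchia's iteration lemma \cite[Chapter II, Lemma B.1]{KS} now gives $\omega(k_0+C)=0$.
\end{proof}

\end{document}
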